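\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\let\Re\undefined
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\supp}{supp}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\DD}{\mathcal D}
\newcommand{\MM}{\mathcal M}
\newcommand{\KK}{\mathcal K}
\newcommand{\OO}{\mathcal O}
\newcommand{\dbar}{\bar\partial}

\title{Planar orthogonal polynomials and the mother body\\ for general potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the polynomials of degree $n$ that are orthogonal for a weight $e^{-NQ}$ on the complex plane, as $n,N\to\infty$ with $n-Nt$ bounded. If $Q$ is real analytic near a regular outer boundary of the droplet, their asymptotic expansion is known outside the droplet and in a thin collar. We prove that it always holds, to all orders and with an exponentially small error, in the whole unbounded component of the complement of the mother body, that is, of the support of the limiting zero distributions. Nothing is assumed about the mother body. This answers a question of Kieburg, Kuijlaars and Lahiry. It follows that the filled mother body is connected and that there are no spurious zeros. The proof rests on a propagation principle that turns an $n$th root upper bound into strong asymptotics.

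We also determine the limiting zero distribution for almost every smooth potential, with no condition on the droplet. In this case the zeros fill the droplet and have the same two-dimensional limit as the eigenvalues of the normal matrix model.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Planar orthogonal polynomials}

We call a potential $Q:\CC\to(-\infty,+\infty]$ \emph{admissible} if it is lower semicontinuous, bounded on some disk, and $Q(z)/\log|z|\to+\infty$ as $z\to\infty$. For real $N>0$, let $P_{n,N}$ be the monic polynomial of degree $n$ with
\begin{equation}\label{orth}
\int_\CC P_{n,N}(z)\,\bar z^k\,e^{-NQ(z)}\,dA(z)=0,\qquad k=0,\dots,n-1,
\end{equation}
where $dA$ is area measure. The eigenvalues of the normal matrix model with potential $Q$ have joint density proportional to
\begin{equation}\label{gas}
\prod_{j<k}|z_j-z_k|^2\prod_{j=1}^n e^{-NQ(z_j)},
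\end{equation}
and $P_{n,N}(z)=\mathbb E\prod_j(z-z_j)$ by Heine's formula. When $n/N\to t>0$, the eigenvalues distribute themselves according to an equilibrium measure, whose support is the droplet.

\subsection{Zeros and mother bodies}

On the real line, zeros and eigenvalues have the same limit. In the planar models that have been solved they do not. There the zeros gather on a system of arcs, and their limiting distribution, the mother body, has the same exterior potential as the droplet. This picture was proposed for polynomial harmonic potentials by Elbau \cite{E07}. It was confirmed for a regularized cubic model in \cite{BK12,BS20} and for a model with discrete rotational symmetry in \cite{BGM17}.

Much attention has gone to the model with $p$ insertions,
\begin{equation}\label{insertions}
Q(z)=|z|^2-2\sum_{k=1}^p c_k\log|z-a_k|,\qquad a_k\in\CC,\quad c_k>0.
\end{equation}
Balogh, Bertola, Lee and McLaughlin \cite{BBLM15} solved the case $p=1$, and Lee and Yang \cite{LY23} treated charges of order $1/N$. Kieburg, Kuijlaars and Lahiry \cite{KKL24} used the multiple orthogonality found in \cite{BKP23} to handle two symmetric insertions with $c_kN$ an integer, in the phase where the mother body lives on an interval. These works apply the steepest descent method to a matrix Riemann--Hilbert problem. That method needs a reduction of \eqref{orth} to contour integrals, and it needs the mother body to be constructed in advance.

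\subsection{General potentials}

Hedenmalm and Wennman \cite{HW21} obtained a full asymptotic expansion of $P_{n,N}$ for general potentials that are real analytic near a regular boundary of the droplet. It is valid outside the droplet and in a shrinking neighborhood of its boundary. Hedenmalm \cite{H24} gave a second proof based on the $\dbar$-problem of \cite{IT07}, and a third approach is in \cite{GW26}. Very recently Hedenmalm \cite{H26} made the error exponentially small, which extends the expansion to a thin collar of fixed width. These methods are local at the boundary and do not reach the zeros.

In \cite[Remark 2.7]{KKL24} it is observed that, in the model treated there, the Hedenmalm--Wennman formula remains true all the way to the mother body. The authors expect this to be a general phenomenon and ask for a general proof. We give such a proof for every potential with the boundary regularity just described. We then show that the picture changes completely without analyticity.

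\section{Statement of results}

\subsection{Droplet and mother body}

Throughout we fix $t>0$ and $T\ge0$, and we let $n\to\infty$ with real $N$ such that
\begin{equation}\label{tau}
\tau=n-Nt\in[-T,T].
\end{equation}
We write $\varphi=Q/(2t)$ and $U^\mu(z)=\int\log\frac1{|z-s|}\,d\mu(s)$. The equilibrium measure $\sigma$ is the probability measure that minimizes $\int(U^\sigma+2\varphi)\,d\sigma$, and the droplet is the compact set $S=\supp\sigma$. By \cite[Theorems I.1.3 and I.4.3]{ST97} there is a constant $\ell$ such that the subharmonic function $V=\ell-U^\sigma$ is locally bounded and
\begin{equation}\label{EL}
V\le\varphi\ \text{ quasi-everywhere on }\CC,\qquad V\ge\varphi\ \text{ on }S.
\end{equation}

\begin{definition}\label{def:regular}
An admissible potential $Q$ is \emph{regular} if there is an analytic Jordan curve $\Gamma$, with exterior domain $E\ni\infty$, such that
\begin{enumerate}
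\item[(a)] $S$ is disjoint from $E$ and contains all points of $\CC\setminus E$ close to $\Gamma$;
\item[(b)] $Q$ is real analytic with $\Delta Q>0$ in a neighborhood of $\Gamma$;
\item[(c)] $V<\varphi$ in $E\setminus\{\infty\}$.
\end{enumerate}
\end{definition}

These are the boundary assumptions of \cite{H26,HW21}. The droplet may have holes, and $Q$ may be singular away from $\Gamma$.

Let $\nu_{n,N}$ be the normalized zero counting measure of $P_{n,N}$. The zeros are uniformly bounded, see Lemma \ref{lem:bounded}. We do not assume that $\nu_{n,N}$ converges.

\begin{definition}\label{def:mother}
Let $\MM$ be the set of weak limit points of $\nu_{n,N}$ in the regime \eqref{tau}. The \emph{support of the mother body} is the compact set
\[
\Sigma=\overline{\bigcup_{\mu\in\MM}\supp\mu}.
\]
We denote by $\DD$ the component of $\overline\CC\setminus\Sigma$ that contains $\infty$, and we call $\overline\CC\setminus\DD$ the \emph{filled mother body}.
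\end{definition}

If the zero distributions converge, then $\Sigma$ is the support of their limit, as in \cite{KKL24}. The definition says only that a compact subset of $\DD$ contains $o(n)$ zeros.

\subsection{Strong asymptotics of the polynomials}

Let $Q$ be regular. Let $F$ be the conformal map from $E$ onto the exterior of the unit circle $\TT$, with $F(z)=z/\rho+\OO(1)$ at infinity and $\rho>0$. In $E$ we put
\[
G(z)=\exp\int\log(z-s)\,d\sigma(s).
\]
Let $H$ be the holomorphic function in $E$ with $H(\infty)=0$ for which $\Re H-\frac14\log\Delta Q$ is constant on $\Gamma$. The leading coefficient of the Hedenmalm--Wennman expansion is
\begin{equation}\label{A0}
A_0(z;\tau)=\bigl(\rho F'(z)\bigr)^{1/2}e^{H(z)}\left(\frac{\rho F(z)}{G(z)}\right)^{\tau},
\end{equation}
with the branches that equal $1$ at infinity. The higher coefficients $A_j(z;\tau)$ are given in $E$ by the recursion in Section \ref{sec:recursion}. Our main result is the following.

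\begin{theorem}\label{thm:main}
Let $Q$ be regular. Then $\overline E\subset\DD$. The function $G$ extends to a single-valued holomorphic function on $\DD\setminus\{\infty\}$, with $\log|G|=-U^\mu$ there for every $\mu\in\MM$, and each $A_j(\cdot\,;\tau)$ extends holomorphically to $\DD$. For every compact $K\subset\DD$ there is a constant $C$ such that $|A_j|\le C^{j+1}j!$ on $K$ and
\begin{equation}\label{main}
\left|\frac{P_{n,N}(z)}{G(z)^n}-\sum_{j=0}^{k-1}\frac{A_j(z;\tau)}{n^j}\right|\le\frac{C^{k+1}k!}{n^k},\qquad z\in K,
\end{equation}
for all $k\ge0$, $n\ge C$ and $|\tau|\le T$.
\end{theorem}

With $k=\lfloor n/C\rfloor$ the error in \eqref{main} is exponentially small. The next theorem describes $\DD$ and shows that it is the largest domain in which \eqref{main} can hold.

\begin{theorem}\label{thm:structure}
Let $Q$ be regular.
\begin{enumerate}
\item[\rm(a)] The filled mother body $\overline\CC\setminus\DD$ is connected.
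\item[\rm(b)] If $T>0$, then $F$ extends holomorphically and without zeros to $\DD\setminus\{\infty\}$.
\item[\rm(c)] There are no spurious zeros. In $\DD$, the zeros of $P_{n,N}$ accumulate only at the zeros of $A_0(\cdot\,;0)$, and a zero of multiplicity $m$ attracts exactly $m$ of them.
\item[\rm(d)] Let $\DD'\ni\infty$ be a domain, and suppose that the germ of $\log|G|$ at infinity extends to a harmonic function $u$ on $\DD'\setminus\{\infty\}$. If
\begin{equation}\label{upper}
\limsup_{n\to\infty,\ |\tau|\le T}\ \frac1n\log|P_{n,N}|\le u\qquad\text{a.e.\ in }\DD',
\end{equation}
then $\DD'\subset\DD$.
\end{enumerate}
\end{theorem}

By part (d), the one-sided $n$th root bound \eqref{upper} already implies the full expansion in $\DD'$. Part (a) rules out many measures that have the correct exterior potential. For example, a droplet may have the exterior potential of two or more point masses, but the zero distributions of a regular potential never converge to such a measure.

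For insertions we obtain the formula of \cite{KKL24} with no symmetry, no integrality condition and no restriction on the shape of the mother body.

\begin{corollary}\label{cor:insertions}
Let $Q$ be given by \eqref{insertions} with arbitrary $p$, $a_k$ and $c_k>0$, and suppose that it is regular. Then $F$ extends to $\DD$, the derivative $F'$ has no zeros there, and
\begin{equation}\label{insasym}
P_{n,N}(z)=\bigl(\rho F'(z)\bigr)^{1/2}\left(\frac{\rho F(z)}{G(z)}\right)^{n-Nt}G(z)^n\bigl(1+\OO(1/n)\bigr)
\end{equation}
uniformly on compact subsets of $\DD$. All zeros of $P_{n,N}$ tend to the filled mother body, which is connected.
\end{corollary}

\begin{remark}
The factor with exponent $n-Nt$ is absent from \cite[Theorem 2.5]{KKL24}. That formula should be read with the $g$-function computed at time $n/N$, as it is in its proof. The identification of the mother body in \cite{KKL24} is a separate result, which we do not reprove.
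\end{remark}

\subsection{Typical smooth potentials}

We identify $\overline\CC$ with the unit sphere by stereographic projection, and let $Y_{l,m}$, for $l\ge0$ and $|m|\le l$, be a real orthonormal basis of spherical harmonics. Choose numbers $\epsilon_l>0$ such that
\begin{equation}\label{eps}
\epsilon_l=\OO(l^{-k})\ \text{ for every }k,\qquad \lim_{l\to\infty}\epsilon_l^{1/l}=1.
\end{equation}
Let $Q_0$ be admissible, with $e^{-Q_0}$ continuous and $Q_0$ of class $C^2$ where it is finite. Let $\chi\ge0$ be a smooth function on the sphere, and consider
\begin{equation}\label{randomQ}
Q=Q_0+\chi\sum_{l,m}\epsilon_l\,\xi_{l,m}Y_{l,m},
\end{equation}
where the $\xi_{l,m}$ are independent and uniformly distributed on $[-1,1]$. The perturbation is $C^\infty$, does not depend on $n$, and can be as small as we wish.

\begin{theorem}\label{thm:smooth}
Fix a sequence $N=N_n$ satisfying \eqref{tau}, and let $\sigma$ be the equilibrium measure of \eqref{randomQ}. Then the following hold almost surely.
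\begin{enumerate}
\item[\rm(a)] Every weak limit point $\mu$ of $\nu_{n,N}$ satisfies $\mu\ge\sigma$ on $\{\chi>0\}$.
\item[\rm(b)] If $\chi\equiv1$, then $\nu_{n,N}$ converges weakly to $\sigma=\frac1{4\pi t}\,\Delta Q\,1_S\,dA$.
\end{enumerate}
\end{theorem}

No regularity or connectivity of the droplet is required here. Since $Q_0$ is arbitrary, part (b) says that zeros and eigenvalues have the same limit for almost every smooth potential, in the sense of prevalence \cite{HSY92}. Equidistribution is familiar for random linear combinations of orthogonal polynomials \cite{SZ99}. In Theorem \ref{thm:smooth} it holds for the orthogonal polynomials themselves. A related effect is the slow off-diagonal decay of Bergman kernels for smooth weights found by Christ \cite{Ch03}.

\begin{remark}[Sharpness]\label{rem:sharp}
The second condition in \eqref{eps} cannot be relaxed to exponential decay. If $\epsilon_l=\OO(e^{-cl})$, $\chi\equiv1$ and $Q_0$ is real analytic, then $Q$ is real analytic. Whenever it is regular, the zeros stay away from $\Gamma$.

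Part (a) explains why $\DD$ has to be defined through the zeros. Take $Q_0=|z|^2$, let $\chi$ be supported in the open disk $|z|<\sqrt t$, and multiply the $\epsilon_l$ by a small constant. Then $V$ and $\varphi$ change by the same function, so $Q$ is regular and $S$, $F$, $G$ and all $A_j$ are unchanged. Yet $\Sigma$ grows from $\{0\}$ to a set containing $\supp\chi$. Hence $\DD$ is not determined by the droplet and the potential near $\Gamma$.
\end{remark}

\subsection{About the proofs and the organisation of the paper}

Section \ref{sec:exterior} establishes the expansion in $E$ with error bounds of Gevrey type. The result and the method of that section are due to Hedenmalm \cite{H24,H26}. We include a proof because we need it for singular potentials, for droplets with holes, and for fixed $t$ with $\tau\ne0$.

The main new step is Proposition \ref{prop:propagation} in Section \ref{sec:propagation}. In $\DD$ we know only that $P_{n,N}/G^n$ is at most $e^{o(n)}$. We cannot subtract the expected expansion and estimate the difference, since its coefficients are not yet known to exist in $\DD$. We use the polynomials of neighboring degrees in their place. Interpolation in the variable $1/n$ at $k$ degrees of size about $Lk$ gives approximations that are defined wherever $G$ is. Their errors are of order $(C/L)^k$ in $E$ and at most $C^k$ elsewhere, with $C$ independent of $L$. For large $L$, the two-constants theorem makes them exponentially small on any given compact set. Theorems \ref{thm:main} and \ref{thm:structure} and Corollary \ref{cor:insertions} are deduced in Section \ref{sec:proofs}.

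Theorem \ref{thm:smooth} is proved in Section \ref{sec:smooth}. For a typical potential, $P_{n,N}(z)$ is not much smaller than its variations with respect to $Q$. These variations carry the size of $P_{n,N}$ from $w$ to $z$ through the reproducing kernel, at a cost that is quadratic in $|z-w|$ on the exponential scale. The limit of $\varphi-\frac1n\log|P_{n,N}|$ is therefore locally constant in the bulk.

\section{Asymptotics outside the droplet}\label{sec:exterior}

\subsection{Preliminaries}

We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(e^{-NQ}dA)$. We always assume \eqref{tau} and $n\ge T+1$. Positive constants $C,c$ may change from line to line and do not depend on $n$, $\tau$ or on the truncation order $k$. In this subsection $Q$ is only assumed admissible.

Since $NQ=2(n-\tau)\varphi$, the growth of $Q$ and \eqref{EL} give
\begin{equation}\label{weightbound}
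e^{2nV-NQ}\le e^{2\tau V-2(\varphi-V)}\le C(1+|z|^2)^{-2}\qquad\text{a.e.}
\end{equation}
For any disk $B$, expansion in its orthogonal monomials shows that
\begin{equation}\label{BW}
|q(z)|\le C_B^{m+1}(1+|z|)^m\|q\|_{L^2(B,dA)},\qquad \deg q\le m .
\end{equation}

\begin{lemma}\label{lem:bounded}
The zeros of $P_{n,N}$ lie in a fixed compact set.
\end{lemma}

\begin{proof}
If $P_{n,N}=(z-z_0)q$, then $z_0\|q\|^2=\langle zq,q\rangle$. Using \eqref{BW} on a disk where $Q$ is bounded, we get $|q(z)|\le C^n(1+|z|)^n\|q\|$. By the growth of $Q$ there is an $r$, independent of $n$, with $\int_{|z|>r}|z||q|^2e^{-NQ}dA\le\|q\|^2$. Hence $|z_0|\le r+1$.
\end{proof}

\begin{lemma}\label{lem:hormander}
Let $f$ be smooth on $\CC$, and holomorphic and $\OO(z^m)$ near infinity. Then there is a polynomial $q$ of degree at most $m$ with
\[
\int|f-q|^2\frac{e^{-2mV}}{(1+|z|^2)^2}\,dA\le\int|\dbar f|^2e^{-2mV}dA.
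\]
\end{lemma}

\begin{proof}
H\"ormander's theorem \cite[Theorem 4.4.2]{Ho90} for the subharmonic weight $2mV$ gives an entire $q$ with this bound. Then $\int|q|^2(1+|z|^2)^{-m-2}dA<\infty$, so $q$ is a polynomial of degree at most $m$.
\end{proof}

The rest of the section proves the following version of the result of \cite{H26}.

\begin{proposition}\label{prop:exterior}
Let $Q$ be regular. There are functions $A_j(\cdot\,;\tau)$, holomorphic near $\overline E$ and with $A_0$ given by \eqref{A0}, such that
\begin{equation}\label{exterior}
\sup_E\left|\frac{P_{n,N}}{G^n}-\sum_{j<k}\frac{A_j}{n^j}\right|\le Cn\left(\frac{Ck}n\right)^k,\qquad 1\le k\le n/C.
\end{equation}
Moreover, $P_{n,N}$ has no zeros in a fixed neighborhood of $\overline E$ for large $n$.
\end{proposition}

\subsection{The conformal coordinate}

After adding a constant to $Q$ we have $\ell=0$, so that $V=\log|G|$ in $E$. Near $\Gamma$ the function $\varphi$ is continuous, so $V\le\varphi$ holds everywhere there, with equality on $S$. By the continuity principle \cite[Theorem 3.1.3]{R95}, $V$ is continuous at $\Gamma$. Thus $\log|G|$ has real analytic boundary values, and $G$ continues across $\Gamma$ without zeros. The inverse $\Phi$ of $F$ continues conformally across $\TT$. Put
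\[
R=2(\varphi-\log|G|)\circ\Phi,\qquad \omega=e^{2\tau\varphi\circ\Phi}.
\]
Then
\begin{equation}\label{weightzeta}
\bigl(|G|^{2n}e^{-NQ}\bigr)\circ\Phi=\omega e^{-nR}=|G\circ\Phi|^{2\tau}e^{-(n-\tau)R},
\end{equation}
where all three expressions are read as zero at points with $Q\circ\Phi=+\infty$.

The function $R$ vanishes on $\TT$ and is positive outside, so its outer normal derivative is nonnegative. Near $\Gamma$ we have $V=\varphi-\frac12 1_E\,R\circ F$, and subharmonicity of $V$ shows that this derivative is also nonpositive. Hence
\begin{equation}\label{gradient}
R=0\quad\text{and}\quad\nabla R=0\qquad\text{on }\TT.
\end{equation}
Since $\Delta R=t^{-1}|\Phi'|^2(\Delta Q)\circ\Phi>0$, we can write near $\TT$
\[
R=\tfrac12v^2,\qquad v(\zeta)=(|\zeta|^2-1)v_1(\zeta),
\]
with $v_1$ real analytic and positive, and $4v_1^2=\Delta R$ on $\TT$. Define $b_0$ by $A_0=\rho F'\cdot b_0\circ F$. It is holomorphic and zero-free near $\{|\zeta|\ge1\}$, with $b_0(\infty)=1$. By \eqref{A0},
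\begin{equation}\label{factor}
v_1=c_\tau\,\omega|b_0|^2\qquad\text{on }\TT,
\end{equation}
where $c_\tau>0$ is a constant that depends continuously on $\tau$.

\subsection{The recursion}\label{sec:recursion}

We extend real analytic functions near $\TT$ to holomorphic functions of $(\zeta,\eta)$, where $\eta$ takes the place of $\bar\zeta$, and we write $b^*(\eta)=\overline{b(\bar\eta)}$. Following \cite{H26}, we use the domains
\[
W_r=\{(\zeta,\eta):|\zeta|>r,\ |\eta|>r,\ |\zeta\eta-1|<1-r\},
\]
with supremum norm $\|\cdot\|_r$. They shrink to $\{(\zeta,\bar\zeta):\zeta\in\TT\}$ as $r\to1$. On the curve $\zeta\eta=1$ we have $v_\eta=\zeta v_1$, where $v_\eta=\partial_\eta v$.

Fix $r_0<r_1<1$ so close to $1$ that the following hold. The continuations above exist for $|\zeta|\ge r_0$. The functions $v_1$, $v_\eta$, $\omega$, $b_0$, $b_0^*$ and their reciprocals are bounded on $W_{r_0}$. Finally, $V=\varphi$ on $\Phi(\{r_0\le|\zeta|\le1\})$.

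\begin{lemma}\label{lem:division}
Let $r_0\le r\le r_1$ and let $y$ be bounded and holomorphic on $W_r$. There are unique $\alpha(\zeta)$, $b(\zeta)$, holomorphic for $|\zeta|>r$ and vanishing at infinity, and $\beta(\zeta,\eta)$, holomorphic on $W_r$, such that
\begin{equation}\label{division}
\omega b^*-(\alpha+v\beta)v_\eta=y.
\end{equation}
All three are bounded by $C\|y\|_r$, with $C$ independent of $r$.
\end{lemma}

\begin{proof}
By \eqref{factor}, the restriction of \eqref{division} to $\eta=1/\zeta$ reads
\[
\frac{b^*}{b_0^*}(1/\zeta)-c_\tau\zeta\alpha(\zeta)b_0(\zeta)=\frac{y}{\omega b_0^*}(\zeta,1/\zeta),\qquad r<|\zeta|<1/r.
\]
The first term on the left must be the sum of the positive powers in the Laurent series of the right-hand side, and the second term the sum of the others. This determines $\alpha$ and $b$. The Laurent projections are uniformly bounded in the supremum norm, since the width of the annulus is bounded below.

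Now $y_1=\omega b^*-\alpha v_\eta-y$ vanishes on $\zeta\eta=1$, and $\beta=y_1/(vv_\eta)$. It suffices to show that $|y_1/(\zeta\eta-1)|\le\|y_1\|_r/d$ with $d=(1-r_1)/4$. This is clear if $|\zeta\eta-1|\ge d$. Otherwise we may assume by symmetry that $|\zeta|\le\sqrt{1+d}$. The disk $x\mapsto(\zeta,(1+x)/\zeta)$, $|x|\le d$, then lies in $W_r$ and passes through $(\zeta,\eta)$. The maximum principle on this disk gives the bound.
\end{proof}

The triple $\alpha_0=1/(c_\tau\zeta b_0)$, $b_0$, $\beta_0=(\omega b_0^*-\alpha_0v_\eta)/(vv_\eta)$ solves \eqref{division} with $y=0$, and $\beta_0$ is bounded on $W_{r_0}$ by the same argument. For $j\ge1$, let $(\alpha_j,b_j,\beta_j)$ be the solution from Lemma \ref{lem:division} with $y=-\partial_\eta\beta_{j-1}$, and define
\[
A_j=\rho F'\cdot b_j\circ F.
\]
Cauchy's estimate gives $\|\partial_\eta\beta\|_{r'}\le C\|\beta\|_r/(r'-r)$ for $r<r'$. Passing from $r_0$ to $r_1$ in $j$ equal steps, we find
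\begin{equation}\label{gevrey}
|\alpha_j|,\ |b_j|,\ |\beta_j|,\ |\partial_\eta\beta_{j-1}|\le(Cj)^j,\qquad j\ge1,
\end{equation}
on $|\zeta|>r_1$ and on $W_{r_1}$, respectively.

\subsection{Proof of Proposition \ref{prop:exterior}}

\begin{proof}
Let $1\le k\le n/C$ with $C$ large. By \eqref{gevrey}, the truncated sums $(\alpha,b,\beta)=\sum_{j<k}n^{-j}(\alpha_j,b_j,\beta_j)$ are uniformly bounded. We write $\varepsilon$ for any bound of the form $C(Ck/n)^k$. Note that $e^{-cn}\le k!/(cn)^k$ is such a bound. On the annulus $r_1<|\zeta|^2<2-r_1$ put
\[
\Psi=\alpha\int_{-\infty}^v e^{-nx^2/2}dx-\frac1n\,\beta e^{-nR}.
\]
The recursion gives
\begin{equation}\label{dbarPsi}
\dbar\Psi=\Bigl((\alpha+v\beta)\dbar v-\tfrac1n\dbar\beta\Bigr)e^{-nR}=\bigl(\omega\bar b-n^{-k}\dbar\beta_{k-1}\bigr)e^{-nR}.
\end{equation}
Let $\kappa_0$ be a smooth cutoff, supported in this annulus and equal to $1$ near $\TT$. Let $\kappa_1=\kappa_0$ inside $\TT$ and $\kappa_1=1$ outside. Define $\widetilde P=G^n\rho F'\cdot(\kappa_1b)\circ F$, extended by zero. Then $\|\widetilde P\|\le C$.

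\emph{Approximate orthogonality.} A polynomial $q$ of degree less than $n$ can be written as $q=G^n\rho F'\cdot\tilde q\circ F$, where $\tilde q$ is holomorphic for $|\zeta|>r_1$ and $\tilde q(\infty)=0$. By \eqref{weightzeta},
\[
\langle q,\widetilde P\rangle=\rho^2\int\kappa_1\tilde q\,\bar b\,\omega e^{-nR}dA,\qquad \rho^2\int_{|\zeta|>r_1}|\tilde q|^2\omega e^{-nR}dA\le\|q\|^2 .
\]
On the support of $\kappa_1-\kappa_0$ we have $R\ge c\log(2+|\zeta|)$, by Definition \ref{def:regular}(c), lower semicontinuity and the growth of $Q$. By the Cauchy--Schwarz inequality and \eqref{dbarPsi}, we therefore get
\[
\rho^{-2}\langle q,\widetilde P\rangle=\int\kappa_0\tilde q\,\dbar\Psi\,dA+\OO(\varepsilon\|q\|)=-\int\tilde q\,\Psi\,\dbar\kappa_0\,dA+\OO(\varepsilon\|q\|).
\]
On the support of $\dbar\kappa_0$ we have $R\ge c$ and $\Psi=\sqrt{2\pi/n}\,\alpha 1_{\{|\zeta|>1\}}+\OO(e^{-nR})$. The error term contributes $\OO(e^{-cn}\|q\|)$. The main term contributes a multiple of $\oint_\TT\tilde q\alpha\,d\zeta$, which vanishes since $\tilde q\alpha=\OO(\zeta^{-2})$. Hence $|\langle q,\widetilde P\rangle|\le\varepsilon\|q\|$.

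\emph{Correction to a polynomial.} On the support of $\dbar\widetilde P$ we have $V=\varphi$ and $|G|^{2n}e^{-2nV}\le e^{-cn}$. Lemma \ref{lem:hormander} and \eqref{weightbound} give a polynomial $\widehat P$ of degree at most $n$ with $\|\widetilde P-\widehat P\|\le Ce^{-cn}$. The same lemma shows that $(\widetilde P-\widehat P)/G^n$, which is holomorphic in $E$, has exponentially small $L^2$ norm for spherical area. Its value at infinity is then exponentially small, so we may normalize $\widehat P$ to be monic. For $q=P_{n,N}-\widehat P$ we get $\|q\|^2=-\langle q,\widehat P\rangle\le\varepsilon\|q\|$. Thus $\|P_{n,N}-\widetilde P\|\le\varepsilon$.

\emph{Pointwise bounds.} The mean value inequality on disks of radius $1/n$ gives
\[
\bigl|(P_{n,N}-\widetilde P)/G^n\bigr|\le n\varepsilon\,e^{nR\circ F/2}
\]
in a fixed neighborhood of $\Gamma$. On $\Gamma$ this is \eqref{exterior}, and the maximum principle extends it to $E$. If $k=\lfloor cn\rfloor$ with $c$ small, then $\varepsilon$ is exponentially small. It follows that $P_{n,N}/G^n=A_0+\OO(1/n)$ in a fixed neighborhood of $\overline E$, where $A_0$ has no zeros.
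\end{proof}

\section{Propagation of asymptotic expansions}\label{sec:propagation}

\subsection{Statement}

In this section $\|\cdot\|_K$ is the supremum norm on $K$.

\begin{proposition}\label{prop:propagation}
Let $X$ be a connected Riemann surface, $X_0\subset X$ a nonempty open set, and $f_n$, $n\ge n_0$, holomorphic functions on $X$. Assume the following.
\begin{enumerate}
\item[\rm(i)] For every compact $K\subset X$ and $\delta>0$ we have $\|f_n\|_K\le C(K,\delta)e^{\delta n}$.
\item[\rm(ii)] There are functions $A_j$ on $X_0$ and a constant $C_0\ge n_0$ such that
\[
\Bigl\|f_n-\sum_{j<k}A_jn^{-j}\Bigr\|_{X_0}\le C_0n\left(\frac{C_0k}n\right)^k,\qquad 1\le k\le n/C_0.
\]
\end{enumerate}
Then the $A_j$ extend holomorphically to $X$. For each compact $K\subset X$ there is a $C$ such that, for all $J\ge0$ and $n\ge C$,
\[
\|A_J\|_K\le C^{J+1}J!,\qquad \Bigl\|f_n-\sum_{j<J}A_jn^{-j}\Bigr\|_K\le\frac{C^{J+1}J!}{n^J}.
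\]
The constant $C$ depends only on $X$, $X_0$, $K$ and the constants in {\rm(i)} and {\rm(ii)}.
\end{proposition}

In particular the $f_n$ are locally bounded, which was not assumed. Polynomial interpolation is combined with the two-constants theorem in a similar way in the Bernstein--Siciak theory of separately analytic functions \cite{Si69}. Fruchard and Zhang \cite{FZ99} proved a different propagation result, from one ray to a sector, for expansions of a bounded holomorphic function. In Proposition \ref{prop:propagation} the large parameter is discrete.

\subsection{Proof of Proposition \ref{prop:propagation}}

\begin{proof}
Fix $K$. By the two-constants theorem there are a compact $K'\subset X$ and $\theta\in(0,1)$ such that every holomorphic function $f$ on $X$ satisfies
\begin{equation}\label{twoconst}
\|f\|_K\le\|f\|_{X_0}^\theta\|f\|_{K'}^{1-\theta}.
\end{equation}
Let $L\ge C_0$ be an integer, to be chosen in Step 3.

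\emph{Step 1: interpolation.} For $k\ge1$ consider the nodes $h_i=1/(L(k+i))$, $0\le i<k$. We have $|h_i-h_j|\ge|i-j|/(4Lk^2)$. On the disk $|h|\le1/(Lk)$ we also have $|h-h_j|\le2/(Lk)$. The moduli of the Lagrange basis polynomials on this disk therefore add up to at most
\[
\sum_{i=0}^{k-1}\frac{(8k)^{k-1}}{i!\,(k-1-i)!}=\frac{(16k)^{k-1}}{(k-1)!}\le(16e)^k.
\]
So for every polynomial $p$ of degree less than $k$,
\begin{equation}\label{lebesgue}
\max_{|h|\le1/(Lk)}|p(h)|\le44^k\max_i|p(h_i)|.
\end{equation}
The constant does not depend on $L$. Let $p_k(z,h)$ be the polynomial in $h$ of degree less than $k$ with
\[
p_k(z,1/n)=f_n(z),\qquad n=Lk,\ L(k+1),\ \dots,\ L(2k-1).
\]
Its coefficients are holomorphic on all of $X$. We are going to estimate the functions
\begin{equation}\label{differences}
\begin{aligned}
q_k(\cdot,h)&=p_{k+1}(\cdot,h)-p_k(\cdot,h),&&|h|\le\frac1{L(k+1)},\\
e_n&=f_n-p_k(\cdot,1/n),&&Lk\le n<L(k+1).
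\end{aligned}
\end{equation}

\emph{Step 2: the estimate on $X_0$.} Put $s_k(h)=\sum_{j<k}A_jh^j$. By (ii) there is a $C_1$, depending only on $C_0$, such that
\[
\|f_n-s_k(1/n)\|_{X_0}\le\lambda_k:=L(C_1/L)^k,\qquad Lk\le n\le2Lk.
\]
Then \eqref{lebesgue} gives $|p_k-s_k|\le44^k\lambda_k$ on $X_0$ for $|h|\le1/(Lk)$. Comparing the orders $k$ and $k+1$ at $n=L(k+1)$, we also get
\[
|s_{k+1}(h)-s_k(h)|=|A_k||h|^k\le\lambda_k+\lambda_{k+1},\qquad |h|\le\frac1{L(k+1)}.
\]
Hence the functions \eqref{differences} are bounded on $X_0$ by $L(C_2/L)^k$, where $C_2$ depends only on $C_0$.

\emph{Step 3: the estimate on $K$.} Only indices $n\le L(2k+1)$ enter in \eqref{differences}. By (i) with $\delta=1/L$ and by \eqref{lebesgue}, these functions are bounded on $K'$ by $C_L(44e^2)^k$, where $C_L$ does not depend on $k$. We now fix $L$ so large that
\[
(C_2/L)^\theta(44e^2)^{1-\theta}\le e^{-1}.
\]
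By \eqref{twoconst}, the functions \eqref{differences} are bounded on $K$ by $Me^{-k}$, for a constant $M$. Put $q_0=p_1=f_L$ and enlarge $M$ so that $\|q_0\|_K\le M$. If we write $q_m=\sum_{j\le m}q_{m,j}h^j$, then Cauchy's estimate gives
\begin{equation}\label{qmj}
\|q_{m,j}\|_K\le Me^{-m}\bigl(L(m+1)\bigr)^j.
\end{equation}

\emph{Step 4: summation.} From $(m+1)^j\le2^jj!\,e^{(m+1)/2}$ we get
\begin{equation}\label{moment}
\sum_{m\ge0}(m+1)^je^{-m}\le5\cdot2^jj!.
\end{equation}
So $\widetilde A_j=\sum_{m\ge j}q_{m,j}$ converges uniformly on $K$, and $\|\widetilde A_j\|_K\le5M(2L)^jj!$. Let $n\ge L$ and $k=\lfloor n/L\rfloor$. Since $p_k=\sum_{m<k}q_m$, we have
\[
f_n-\sum_{j<J}\frac{\widetilde A_j}{n^j}=e_n+\sum_{m<k}\ \sum_{J\le j\le m}\frac{q_{m,j}}{n^j}-\sum_{m\ge k}\ \sum_{j<J,\ j\le m}\frac{q_{m,j}}{n^j}.
\]
Put $x_m=L(m+1)/n$. Then $x_m\le1$ for $m<k$ and $x_m>1$ for $m\ge k$. By \eqref{qmj}, every term in either double sum is at most $Me^{-m}x_m^j\le Me^{-m}x_m^J$ on $K$. Also $\|e_n\|_K\le Me^{-k}x_k^J$. With \eqref{moment} we conclude that
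\[
\Bigl\|f_n-\sum_{j<J}\widetilde A_jn^{-j}\Bigr\|_K\le2M\sum_{m\ge0}(m+1)e^{-m}x_m^J\le20M\,\frac{(2L)^J(J+1)!}{n^J}.
\]
The coefficients of an asymptotic expansion are unique. Hence the $\widetilde A_j$ obtained from different compact sets agree, they define holomorphic functions on $X$, and they equal $A_j$ on $X_0$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:structure} and Corollary \ref{cor:insertions}}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}
Proposition \ref{prop:exterior} shows that $\overline E\subset\DD$, and that $-U^\mu=\log|G|$ near infinity for every $\mu\in\MM$. These potentials are harmonic in the connected set $\DD\setminus\{\infty\}$, so they all agree there. Call the common function $u=-U^\mu$. Then $G$ continues analytically along every path in $\DD\setminus\{\infty\}$, and all its branches have modulus $e^u$. At this stage $G$ may be multivalued.

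Let $X$ be the universal covering surface of $\DD$, and let $X_0$ be a copy of $E$ in $X$ on which $G$ is the original branch. For fixed $\tau$, the functions
\[
f_n=P_{n,N}/G^n,\qquad N=(n-\tau)/t,
\]
are holomorphic on $X$, also at the points above infinity. Their moduli are single-valued on $\DD$. Condition (ii) of Proposition \ref{prop:propagation} is \eqref{exterior}.

We claim that (i) holds uniformly in $\tau$. By Lemma \ref{lem:bounded}, only large $n$ need to be considered, and by \eqref{exterior} we may stay away from infinity. If the claim fails, there are $\delta>0$, pairs $(n_i,N_i)$ as in \eqref{tau} with $n_i\to\infty$, and points $z_i\to z\in\DD\setminus\{\infty\}$ such that
\[
-U^{\nu_{n_i,N_i}}(z_i)\ge u(z_i)+\delta.
\]
We may assume that $\nu_{n_i,N_i}\to\mu\in\MM$. The principle of descent \cite[Theorem I.6.8]{ST97} gives $-U^\mu(z)\ge u(z)+\delta$, a contradiction.

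Proposition \ref{prop:propagation} now gives the required estimates on $X$, uniformly in $\tau$. It remains to descend to $\DD$. For a covering transformation $\gamma$ we have $G\circ\gamma=\lambda G$ with $|\lambda|=1$, and so $f_n\circ\gamma=\lambda^{-n}f_n$. Both $f_n$ and $f_n\circ\gamma$ converge, and the limit $A_0$ of $f_n$ is not identically zero. Thus the sequence $\lambda^{-n}$ converges, which forces $\lambda=1$. Hence $G$, the $f_n$ and the $A_j$ are single-valued on $\DD$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:structure}}

\begin{proof}
(a) Suppose that $\overline\CC\setminus\DD$ is disconnected. Then there is a smooth Jordan curve $\gamma\subset\DD\setminus\{\infty\}$ that has points of $\partial\DD\subset\Sigma$ on both sides. Since $\log|G|=-U^\mu$, the increment of $\arg G$ along $\gamma$ equals $2\pi$ times the mass of $\mu$ inside $\gamma$. This mass is therefore the same for all $\mu\in\MM$. Some measure in $\MM$ charges the inside and some measure charges the outside, so the mass lies strictly between $0$ and $1$. This is impossible, because $G$ is single-valued.

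(b) Let $\vartheta=\log(\rho F/G)$ in $E$, with $\vartheta(\infty)=0$. By \eqref{A0},
\[
e^{\tau\vartheta}=A_0(\cdot\,;\tau)/A_0(\cdot\,;0),
\]
and the right-hand side is meromorphic in $\DD$. So $\vartheta'$ extends meromorphically to $\DD$ with at most simple poles. Each residue belongs to $\tau^{-1}\mathbb Z$ for every $\tau\in(0,T]$, and is therefore zero. By (a), $\DD$ is simply connected. Hence $\vartheta$ extends holomorphically to $\DD$, and $F=\rho^{-1}Ge^\vartheta$.

(c) By \eqref{main}, the functions $e^{-\tau\vartheta}P_{n,N}/G^n$ converge to $A_0(\cdot\,;0)$ locally uniformly in $\DD$. The first factor is omitted if $T=0$. Now apply Hurwitz's theorem.

(d) Let $\mu\in\MM$. Along a suitable sequence, $\frac1n\log|P_{n,N}|$ tends to $-U^\mu$ in $L^1_{\rm loc}$ and almost everywhere. So the subharmonic function $-U^\mu-u$ is nonpositive almost everywhere in $\DD'\setminus\{\infty\}$, and hence everywhere. It vanishes near infinity, so by the maximum principle it vanishes identically. Thus $\mu(\DD')=0$. It follows that $\DD'$ is disjoint from $\Sigma$, and $\DD'\subset\DD$.
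\end{proof}

\subsection{Proof of Corollary \ref{cor:insertions}}

\begin{proof}
Here $H=0$, so $\rho F'=A_0(\cdot\,;0)^2$. This function is holomorphic in the simply connected domain $\DD$ and is $1+\OO(z^{-2})$ at infinity. Hence $F$ extends to $\DD$. By \eqref{gradient},
\[
\bar z=\mathcal S(z):=t\,\frac{G'(z)}{G(z)}+\sum_{k=1}^p\frac{c_k}{z-a_k},\qquad z\in\Gamma,
\]
and $\mathcal S$ is meromorphic near $\overline E$. The formula $\Phi(\zeta)=\overline{\mathcal S(\Phi(1/\bar\zeta))}$ then extends $\Phi$ to a rational function. The identity $\Phi(F(z))=z$ persists in $\DD$, so $F'$ has no zeros there. Thus $A_0$ has no zeros in $\DD$, and \eqref{insasym} is the case $k=1$ of \eqref{main}. The last assertion follows from Theorem \ref{thm:structure}.
\end{proof}

\section{Proof of Theorem \ref{thm:smooth}}\label{sec:smooth}

In this section $Q$ has the form \eqref{randomQ} and $P_n=P_{n,N}$. We write $\KK_n(z,w)$ for the reproducing kernel of the polynomials of degree less than $n$ in $L^2(e^{-NQ}dA)$, and $B(w,s)$ for the disk with center $w$ and radius $s$. We define the bulk as
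\[
S^\circ=\{z\in\operatorname{int}S:\Delta Q(z)>0\}.
\]

\subsection{Two facts about the bulk}

The following facts are standard and hold for every value of the $\xi_{l,m}$.

\begin{lemma}\label{lem:bulk}
\begin{enumerate}
\item[\rm(a)] We have $\sigma(S^\circ)=1$.
\item[\rm(b)] We have $\frac1n\log\KK_n(w,w)\to2\varphi(w)$ uniformly on compact subsets of $S^\circ$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since $Q$ is $C^2$ near $S$, the function $V$ is $C^{1,1}$ near $S$ and $\sigma=\frac1{2\pi}\Delta\varphi\,1_S\,dA$, see \cite{C98} and \cite[Section 3]{HM13}. It suffices to show that $\partial S\cap\{\Delta\varphi>0\}$ has zero area. We recall the porosity argument from \cite{C98}.

The function $\psi=\varphi-V\ge0$ vanishes on $S$. Let $x\in\partial S$ with $\Delta\varphi\ge4c$ on $B(x,3s)$, and choose $y\in B(x,s)\setminus S$. The function $\psi(z)-c|z-y|^2$ is subharmonic in $B(y,s)\setminus S$, nonnegative at $y$, and negative on $S$. Hence $\psi\ge cs^2$ at some point of $\partial B(y,s)$. Since $|\nabla\psi|\le Cs$ on $B(x,3s)$, the set $B(x,3s)\setminus S$ contains a disk of radius comparable to $s$. This holds for all small $s$, so $x$ is not a density point of $S$. Lebesgue's density theorem completes the proof.

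(b) The mean value inequality on $B(w,1/n)$ gives $\KK_n(w,w)\le Cn^2e^{2n\varphi(w)}$. For the lower bound put
\[
l_w(z)=\varphi(w)+2\partial\varphi(w)(z-w)+\partial^2\varphi(w)(z-w)^2.
\]
On a disk $B(w,s)\subset S^\circ$ of fixed small radius we have $V=\varphi\ge\Re l_w+c|z-w|^2$. Apply Lemma \ref{lem:hormander} with $m=n-1$ to $f=\kappa e^{ml_w}$, where $\kappa$ is a cutoff supported in $B(w,s)$ and equal to $1$ on $B(w,s/2)$. The right-hand side in that lemma is $\OO(e^{-cn})$. The resulting polynomial $q$ has $\|q\|\le C$ by \eqref{weightbound}. The mean value inequality for $f-q$ gives $|q(w)|\ge\frac12e^{m\varphi(w)}$ for large $n$. Finally, $\KK_n(w,w)\ge|q(w)|^2/\|q\|^2$.
\end{proof}

\subsection{Variation of the potential}

Let $\psi$ be bounded, continuous and real. The derivative of $P_n$ in the direction $Q+x\psi$ is a polynomial of degree less than $n$. Differentiating \eqref{orth}, we find that it is given by
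\begin{equation}\label{variation}
\frac{d}{dx}P_n(z)=N\int\psi(w)\,\KK_n(z,w)P_n(w)e^{-NQ(w)}dA(w).
\end{equation}

\begin{lemma}\label{lem:anticonc}
Almost surely, for almost every $z\in\CC$ and all sufficiently large $n$,
\begin{equation}\label{anticonc}
\max_{l\le n^2,\ |m|\le l}\left|\frac{\partial P_n(z)}{\partial\xi_{l,m}}\right|\le n^{13}|P_n(z)|+e^{-n^2}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $z$, $l$, $m$ and all random variables except $x=\xi_{l,m}$. Let $\mathbb E_0$ be the expectation for \eqref{gas} at $x=0$, and put $\Xi=N\epsilon_l\sum_j(\chi Y_{l,m})(z_j)$. By Heine's formula, $P_n(z)=D(x)/Z(x)$ with
\[
D(x)=\mathbb E_0\Bigl[e^{-x\Xi}\prod_j(z-z_j)\Bigr],\qquad Z(x)=\mathbb E_0\bigl[e^{-x\Xi}\bigr].
\]
The series in \eqref{randomQ} and its individual terms are uniformly bounded. So the constants below do not depend on $l$, $m$ or the frozen variables.

We have $|\Xi|\le Cn^2$. We also have $\mathbb E_0\prod_j|z-z_j|\le e^{Cn^2}$. Indeed, the integral of \eqref{gas} is at least $e^{-Cn^2}$, as one sees by restricting to a disk where $Q$ is bounded. The numerator is estimated with $|z_j-z_k|\le(1+|z_j|)(1+|z_k|)$ and $\int(1+|w|)^{2n}e^{-NQ}dA\le e^{Cn}$.

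Thus $|D^{(j)}(0)|\le e^{Cn^2}(Cn^2)^j$. For large $n$, the Taylor polynomial $\Pi$ of $D$ of degree $n^3$ satisfies
\[
|D-\Pi|+|D'-\Pi'|\le e^{-n^3}\qquad\text{on }[-1,1].
\]
If $\Pi\not\equiv0$, discard those $x$ that lie within $n^{-9}$ of a zero of $\Pi$. They have probability at most $n^{-6}$. For all other $x$ we have $|\Pi'|\le n^{12}|\Pi|$. Since $Z\ge e^{-Cn^2}$ and $|Z'|\le Cn^2Z$ on $[-1,1]$, we get for these $x$ and large $n$
\[
|(D/Z)'|\le n^{13}|D/Z|+e^{-n^2}.
\]
So \eqref{anticonc} fails with probability at most $(n^2+1)^2n^{-6}$, which is summable. The Borel--Cantelli lemma gives the statement for each fixed $z$, and Fubini's theorem completes the proof.
\end{proof}

\subsection{Testing against spherical harmonics}

The next lemma is deterministic. It shows that the integral \eqref{variation} cannot have exponential cancellation for all harmonics of degree $\OO(n)$ at once.

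\begin{lemma}\label{lem:testing}
Suppose that $\chi(w_0)>0$ and $Q(w_0)<\infty$, and let $\delta>0$. There is an $L$ such that, for large $n$ and all polynomials $q_1,q_2$ of degree at most $n$, the function $h=q_1\bar q_2e^{-NQ}$ satisfies
\[
|h(w_0)|\le e^{3\delta n}\max_{l\le Ln,\ |m|\le l}\left|\int\chi Y_{l,m}\,h\,dA\right|.
\]
\end{lemma}

\begin{proof}
Choose a disk $B$ centered at $w_0$ on which $\chi\ge c$ and $NQ\le NQ(w_0)+\delta n$. Let $B'$ be the concentric disk of half the radius. Let $\eta>0$ be small. By the Weierstrass theorem there is a finite sum $s\ge0$ of spherical harmonics such that $\gamma(w)=s(w)/(1+|w|^2)$ satisfies
\[
\gamma\ge1\ \text{ on }B',\qquad\gamma\le e^\delta\ \text{ on }B,\qquad s\le\eta\ \text{ outside }B.
\]
For $j,k\le n$, the function $w^j\bar w^k/(1+|w|^2)^n$ is a polynomial of degree at most $n$ in the Cartesian coordinates of the sphere. Therefore $\phi=\bar q_1q_2\gamma^n$ is a linear combination of the $Y_{l,m}$ with $l\le Ln$, where $L=1+\deg s$.

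Put $I=\|\phi\|_{L^2(B,dA)}$, so that $\|q_1q_2\|_{L^2(B',dA)}\le I$. The mean value inequality gives $|q_1q_2(w_0)|\le CI$. By \eqref{BW} on $B'$, we have $|\phi|\le(C\eta)^nI$ outside $B$, with $C$ independent of $\eta$. We fix $\eta$ with $C\eta\le1$. Then the $L^2$ norm of $\phi$ on the sphere is at most $CI$, and the moduli of its coefficients add up to at most $C(Ln+1)I$.

The function $\chi h\phi=\chi|q_1q_2|^2\gamma^ne^{-NQ}$ is nonnegative. Restricting its integral to $B$, we obtain
\[
c\,e^{-2\delta n-NQ(w_0)}I^2\le\int\chi h\phi\,dA\le C(Ln+1)\,I\max_{l\le Ln,\ |m|\le l}\left|\int\chi Y_{l,m}h\,dA\right|.
\]
Since $|h(w_0)|\le CIe^{-NQ(w_0)}$, the lemma follows.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Fix a realization for which the conclusion of Lemma \ref{lem:anticonc} holds. By \eqref{eps}, we have $\min_{l\le Ln}\epsilon_l\ge e^{-o(n)}$ for each $L$. We combine \eqref{variation} for $\psi=\epsilon_l\chi Y_{l,m}$ with \eqref{anticonc}, and apply Lemma \ref{lem:testing} to $q_1=P_n$ and $q_2=\KK_n(\cdot,z)$. For almost every $z$ and every $w$ in the open set $O=S^\circ\cap\{\chi>0\}$, this gives
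\begin{equation}\label{transport}
|\KK_n(z,w)P_n(w)|e^{-NQ(w)}\le e^{o(n)}\bigl(|P_n(z)|+e^{-n^2}\bigr).
\end{equation}

Let $\nu_{n,N}\to\mu$ along a subsequence. Passing to a further subsequence, we may assume that
\[
\varphi-\tfrac1n\log|P_n|\to\Lambda:=\varphi+U^\mu\qquad\text{a.e.\ in }O.
\]
The limit is finite almost everywhere. Consider the symmetric function
\[
d_n(z,w)=\varphi(z)+\varphi(w)-\tfrac1n\log|\KK_n(z,w)|.
\]
Taking logarithms in \eqref{transport}, and then exchanging $z$ and $w$, we find
\begin{equation}\label{Lambda}
|\Lambda(z)-\Lambda(w)|\le\liminf_{n\to\infty}d_n(z,w)
\end{equation}
for all $z,w\in O$ outside a null set.

Let $w$ range over a compact subset of $O$ and let $s>0$ be small. By Lemma \ref{lem:bulk}(b) and the Cauchy--Schwarz inequality, we have $d_n(w,w)\to0$ and $d_n(\cdot,w)\ge-o(1)$ uniformly on $B(w,s)$. Since $\log|\KK_n(\cdot,w)|$ is subharmonic and $\varphi$ is $C^2$,
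\[
\frac1{\pi s^2}\int_{B(w,s)}d_n(z,w)\,dA(z)\le d_n(w,w)+Cs^2.
\]
By Fatou's lemma and \eqref{Lambda}, for almost every $w$,
\[
\frac1{\pi s^2}\int_{B(w,s)}|\Lambda(z)-\Lambda(w)|\,dA(z)\le Cs^2.
\]
If $\kappa_s$ is a standard mollifier supported in $B(0,s)$, it follows that
\[
\nabla(\Lambda*\kappa_s)(w)=\int\bigl(\Lambda(z)-\Lambda(w)\bigr)\nabla\kappa_s(w-z)\,dA(z)=\OO(s).
\]
Letting $s\to0$, we get $\nabla\Lambda=0$ in $O$ in the sense of distributions. Hence $2\pi\mu=\Delta\varphi\,dA$ in $O$, that is, $\mu=\sigma$ on $O$. Part (a) now follows from Lemma \ref{lem:bulk}(a).

If $\chi\equiv1$, then $\mu\ge\sigma$ on $\CC$. Both are probability measures, so $\mu=\sigma$. By Lemma \ref{lem:bounded} the whole sequence converges, which proves part (b).
\end{proof}

\section{Conclusion and further work}

For regular potentials, strong asymptotics outside the mother body follow from weak asymptotics, and even from the upper bound \eqref{upper}. In a given model, what remains to be done in this region is to locate $\Sigma$. Theorem \ref{thm:main} does not do this, and it does not assert that $\MM$ consists of one measure. By Remark \ref{rem:sharp}, any description of $\Sigma$ has to use the potential inside the droplet. For almost every smooth potential, Theorem \ref{thm:smooth} settles both the existence and the form of the limit.

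We have not treated the behavior of the polynomials on $\Sigma$ or in the bounded components of its complement, where exponentials other than $G^n$ take part. Droplets with several outer boundary curves are also outside the scope of Theorem \ref{thm:main}. There one expects coefficients that are quasi-periodic in $n$, and the interpolation in Section \ref{sec:propagation} would have to be replaced by a scheme that respects these oscillations.

Proposition \ref{prop:propagation} makes no use of orthogonality. It applies to any sequence of polynomials for which an expansion with Gevrey bounds is known near one point, and it may be useful in other problems where only the limiting zero distribution has been found.

\end{document}
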